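# The vanishing dissipation limit to small BV solutions of the full Euler system

Claude

*Autonomous unpublished manuscript*

**Abstract.** Eo, Eun and Kang proved that a single weak shock of the full Euler system is stable among vanishing dissipation limits of the Brenner–Navier–Stokes–Fourier system, for one choice of transport coefficients and a sufficiently cold gas. We prove stability for every entropy solution of small total variation, at any temperature, and for a wide class of coefficients. The perturbations may be arbitrarily large. For constant coefficients this gives an unconditional convergence theorem. The result also holds for the classical Navier–Stokes–Fourier system if the density stays bounded above and below.

## 1. Results

### 1.1 Setting

Let $U=(v,u,\theta)$ denote specific volume, velocity and temperature. Put $p=R\theta/v$, $c_v=R/(\gamma-1)$ and $s=R\log v+c_v\log\theta$, where $R>0$ and $\gamma>1$. In mass coordinates we consider
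$$v_t-u_x=(J_1)_x,\qquad u_t+p_x=(J_2)_x,\qquad c_v\theta_t+pu_x=(J_3)_x+J_2u_x,\tag{1.1}$$
$$J=\frac{\nu}{v}\big(\tau(\theta)v_x,\ \mu(\theta)u_x,\ \kappa(\theta)\theta_x\big).$$
For $\nu=0$, in conservation form, this is the full Euler system. The coefficients are smooth, and we assume one of the following.

**(B) Brenner–Navier–Stokes–Fourier (BNSF).** The coefficients are positive and $(\theta\tau')^2\le C\tau\kappa$. For $\theta\ge1$, all three are comparable to $\theta^\beta$ for some $\beta\ge0$. For $\theta\le1$,
$$\tau\le C,\qquad \theta+\mu+\kappa\le C\tau,\qquad \theta^2\le C\kappa .$$

**(N) Navier–Stokes–Fourier (NSF).** Here $\tau\equiv0$, and $\mu,\kappa$ lie between two positive constants. The solutions considered satisfy $1/\bar v\le v\le\bar v$, with $\bar v$ independent of $\nu$.

Case (B) assumes no uniform bound on the solutions. It contains:

- constant coefficients;
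- $\tau,\mu,\kappa$ proportional to $\theta^\beta$ with $0\le\beta\le1$, which allows Brenner's relation $\tau=\kappa/c_p$;
- the coefficients $\tau=\tau_0+\theta^2$, $\mu=\kappa=\theta^2$ of [7].

Let $\underline U$ be smooth and equal to constant states $U_l,U_r$ near $-\infty,+\infty$. A *strong solution* on $[0,T]$ satisfies
$$U-\underline U\in L^\infty(0,T;H^1),\qquad J\in L^2(0,T;H^1),\qquad \inf v>0,\quad\inf\theta>0.$$
This includes the class used in [7]. Strong solutions have $U_t\in L^2$ and are bounded and uniformly continuous.

With $\Phi(z)=z-1-\log z$, the relative energy with respect to a state $b=(v_b,u_b,\theta_b)$ is
$$E(U|b)=\tfrac12(u-u_b)^2+R\theta_b\Phi(v/v_b)+c_v\theta_b\Phi(\theta/\theta_b).$$
It is $\theta_b$ times the relative entropy. We write $S_t$ for the standard semigroup of small BV entropy solutions of the Euler system.

### 1.2 Previous results

Bianchini and Bressan [1] obtained all small BV solutions as limits of artificial viscosity. For physical viscosity and **barotropic** flow, Kang and Vasseur [12, 13] treated one weak shock, and Chen, Kang and Vasseur [5] treated all small BV solutions. Boundary problems and planar shocks in two dimensions followed [16, 3].

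For the **full** Euler system, the results known to me concern special discontinuous solutions. These include contact and entropy waves [14, 10], rarefactions [11], and shocks or Riemann solutions with viscous data that are specially prepared or small on the viscous scale [17, 18]. Chen, Faile and Krupa [4] proved Hölder stability of small BV solutions among bounded inviscid solutions with strong traces. They name the non-isentropic inviscid limit as a future goal.

For shocks under arbitrarily large viscous perturbations, the best result is that of Eo, Eun and Kang [7]. It concerns one weak shock, with $\tau=\tau_0+\theta^2$, $\mu=\kappa=\theta^2$, under the restriction
$$\theta_-\le\tfrac13\sqrt{R\tau_0/(R+R\gamma+(\gamma-1)^2)}.\tag{1.2}$$

### 1.3 The new theorem

**Theorem 1.** *Assume (B) or (N), and fix any state $U_*$ with $v_*,\theta_*>0$. There are $\delta_0,C>0$, depending only on $U_*$, $R$, $\gamma$, the coefficients and (in case (N)) $\bar v$, with the following property.*

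*Let $U_0$ have total variation $V$, with $V+\|U_0-U_*\|_\infty\le\delta_0$ and $U_0-\underline U\in L^1$. Let $U^\nu$ be strong solutions of (1.1) on $[0,T]$ with*
$$e_0:=\limsup_{\nu\to0}\int E(U^\nu(0)|U_0)\,dx<\infty .$$
*Then there are step functions $\psi^\nu(t,\cdot)$, of total variation at most $CV$, such that*
$$\limsup_{\nu\to0}\ \sup_{t\le T}\int E(U^\nu(t)|\psi^\nu(t))\,dx\le Ce_0,\tag{1.3}$$
$$\limsup_{\nu\to0}\ \sup_{t\le T}\|\psi^\nu(t)-S_tU_0\|_{L^1}\le C\big(\sqrt{VTe_0}+e_0\big).\tag{1.4}$$
*Consequently,*
$$\limsup_{\nu\to0}\ \sup_{t\le T}\int E(U^\nu(t)|S_tU_0)\,dx\le C\big(e_0+V^{3/2}\sqrt{Te_0}\big).\tag{1.5}$$
*If $U_0$ is a single shock, then $\psi^\nu(t)$ is a translate of $U_0$.*

For a single shock of strength $\varepsilon$, (1.3) is the stability inequality of [7], before passage to weak limits, now without (1.2). Estimate (1.4) bounds the error in the shock position by $C(\sqrt{Te_0/\varepsilon}+e_0/\varepsilon)$. The bound in [7] is $C(T)(\sqrt{e_0}+e_0^3)/\varepsilon$.

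The main gain is that $S_tU_0$ may contain infinitely many interacting shocks, rarefactions and contacts. If $e_0=0$, the whole family $U^\nu$ converges strongly to it.

**Corollary 2.** *Let $\tau,\mu,\kappa$ be positive constants. Let $U_0-(1,0,1)$ be integrable with small total variation. Then (1.1), with $U_0$ mollified at scale $\nu$ as initial datum, has a global solution $U^\nu$. For every $T$,*
$$\sup_{t\le T}\int E(U^\nu(t)|S_tU_0)\,dx\to0\qquad(\nu\to0).$$

Indeed, [8, Theorem 1.1] gives a global solution in $(1,0,1)+(C_tH^3\cap L^2_tH^4)$, with $v,\theta$ bounded below on bounded time intervals. It applies to every datum in $(1,0,1)+H^3$ with $\inf v,\inf\theta>0$. Now use (1.5) with $e_0=0$.

For other coefficients, existence of the viscous solutions is assumed, as in [7]. I do not remove the smallness of $V$, or the density bound in case (N).

### 1.4 Method

Weighted relative entropy with shifts, and the use of a nonlinear Poincaré inequality, are due to Kang and Vasseur [12]. Front tracking with shifted shocks comes from [6, 5]. Using the entropy gain to control the shifts comes from [4]. Pointwise control of extreme states by the dissipation follows [7].

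There are two main new ingredients. First, each shock is represented by a compactly supported layer whose position and rear tail are repeatedly optimized. This keeps large amounts of energy out of the tails. Second, contacts and rarefactions remain discontinuous even for $\nu>0$. They are placed on lines where the viscous fluxes are small, and interactions are arranged by moving acoustic fronts only in their direction of travel.

## 2. Preliminaries

All comparison states lie within distance $O(\rho)$ of $U_*$, where $\rho$ is small. Write $E_*=E(U|U_*)$. The symmetry $(x,u)\mapsto(-x,-u)$ exchanges 1-waves and 3-waves, so we prove statements only for 3-waves. *Forward* means rightward for 3-waves and leftward for 1-waves.

### 2.1 Relative energy and sharp fronts

Put $q=(p-p_b)(u-u_b)$ and $\zeta=(p_b-R\theta_b/v,\ u-u_b,\ 1-\theta_b/\theta)$. For constant $b$, system (1.1) gives
$$\partial_tE+\partial_x(q-\zeta\cdot J)=-\theta_b\,\mathsf d,\qquad 
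\mathsf d=\frac\nu v\Big(\frac{R\tau v_x^2}{v^2}+\frac{\mu u_x^2}{\theta}+\frac{\kappa\theta_x^2}{\theta^2}\Big).\tag{2.1}$$
When $b$ varies along a curve and $U$ is fixed,
$$\dot E=-\dot u_b(u-u_b)+\dot p_b(v-v_b)-\dot\theta_b(s-s_b),\qquad |\dot E|\le C|\dot b|(\sqrt E+E).\tag{2.2}$$
Gronwall's inequality then gives
$$E(U|b')\le2E(U|b)+C|b-b'|^2.\tag{2.3}$$

We study functionals
$$F(t)=\int a\,E(U|\psi)\,dx,\qquad 1\le a\le2 .$$
Regions where $(a,\psi)$ is constant contribute $-\int a\theta_\psi\mathsf d\,dx\le0$ to $\dot F$. Suppose $\psi$ jumps from $b_-$ to $b_+$ along a line of speed $\Lambda$, and $a$ is constant nearby. By (2.1), this jump contributes
$$a\big([q]-\Lambda[E]-[\zeta]\cdot J\big),$$
where $[\cdot]$ is the value for $b_+$ minus the value for $b_-$. Moreover,
$$|[\zeta]\cdot J|\le C|[b]|\,\Pi,\qquad \Pi:=(1+1/v)|J_1|+|J_2|+|J_3|/\theta,\tag{2.4}$$
$$[q]=-[u_b]\,p-[p_b]\,u+[p_bu_b].\tag{2.5}$$
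In particular, $[q]=0$ at a contact discontinuity, whose speed is $\Lambda=0$.

**Lemma 3.** *Let $b_\pm$ be joined by a rarefaction of size $\sigma$, and put $\Lambda=[p_b]/[u_b]$. Then $[q]-\Lambda[E]\le C\sigma^2$ for every $U$. Moving the jump forward across an interval $I$ increases $F$ by at most $C\int_I\sqrt{1+E_*}\,dx$.*

*Proof.* For a 3-rarefaction, $[u_b],[p_b],[\theta_b]$ are positive. The speed $\Lambda$ is a mean of the sound speed over the wave. The terms containing $u$ cancel, so
$$[q]-\Lambda[E]=-[u_b]\Big\{p(v,s)+\Lambda^2v-\Lambda\frac{[\theta_b]}{[u_b]}\,s\Big\}+\text{const}.$$
The function $p(v,s)=Re^{s/c_v}v^{-\gamma}$ has positive definite Hessian. The expression in braces has gradient $O(\sigma)$ at $b_-$, so it is everywhere at least its value at $b_-$ minus $C\sigma^2$. At $U=b_-$, the left side is $O(\sigma^2)$. This proves the first claim.

For the second, $-[E]=[u_b]u-[p_b]v+[\theta_b]s+O(1)$, and $|u|+s_+\le C\sqrt{1+E_*}$. ∎

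To control extreme states, let $f^2=\tau(1+v+\theta)/v$ in case (B), and $f^2=1+\theta$ in case (N). We have $1+v+\theta+u^2\le C(1+E_*)$, and
$$J_1^2\le C\nu\mathsf d\,\tau v,\qquad J_2^2\le\nu\mathsf d\,\mu\theta/v,\qquad J_3^2\le\nu\mathsf d\,\kappa\theta^2/v.\tag{2.6}$$
In case (B), $|v\,\partial_v\log f|\le C$ and $\tau(\theta\,\partial_\theta\log f)^2\le C\kappa$. Hence, in both cases,
$$\begin{gathered}p\le Cf^2,\qquad \nu f_x^2\le C(1+E_*)\,\mathsf d,\\
(1+1/v)|J_1|+(1+|u|)|J_2|+(1+1/\theta)|J_3|\le Cf\sqrt{\nu\mathsf d(1+E_*)}.\end{gathered}\tag{2.7}$$

### 2.2 Shock profiles

Set
$$c_*=\sqrt{\gamma p_*/v_*},\qquad r=\big(1,-c_*,-(\gamma-1)\theta_*/v_*\big),\qquad A=\frac{(\gamma+1)c_*^3}{2v_*},$$
$$|z|_*^2=\frac{R\theta_*\tau(\theta_*)}{v_*^3}z_1^2+\frac{\mu(\theta_*)}{v_*}z_2^2+\frac{\kappa(\theta_*)}{v_*\theta_*}z_3^2 .$$
For $b=U_*$ and $W=U-U_*$, the quadratic part of $q-c_*E$ is
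$$-\frac{c_*}2\Big[\big(W_2-dp(W)/c_*\big)^2+\frac{\theta_*}{\gamma c_v}\,ds(W)^2\Big].\tag{2.8}$$
It is nonpositive, with kernel $\mathbb Rr$. On the line $W=wr$, direct expansion gives
$$\begin{aligned}p-p_*&=-c_*^2w+\frac{c_*^2}{v_*}w^2+O(w^3),& s-s_*&=-\frac{R\gamma}{2v_*^2}w^2+O(w^3),\\
E&=c_*^2w^2+\frac{(\gamma-2)c_*^2}{3v_*}w^3+O(w^4),& q-c_*E&=-\tfrac23Aw^3+O(w^4).\end{aligned}\tag{2.9}$$

**Lemma 4.** *Let $(b_-,b_+)$ be a 3-shock of speed $\Lambda$ and strength $\varepsilon=v_+-v_->0$. For $\nu=1$ there is a travelling wave $\tilde U(y(x-\Lambda t))$, with $\tilde U(0)=b_-$ and $\tilde U(1)=b_+$, such that*
$$\partial_y\tilde U=\varepsilon(r+O(\rho)),\qquad y'=\omega_0(y):=\varepsilon k(y)\,y(1-y),\qquad k=A/|r|_*^2+O(\rho).$$

*Proof.* We use the centre manifold argument of Majda and Pego [15]; see also [9]. With $z=U-b_-$, the integrated travelling wave equations are
$$J_1=-\Lambda z_1-z_2,\qquad J_2=-\Lambda z_2+p-p_-,\qquad J_3=-\Lambda c_vz_3+p_-z_2+\tfrac12\Lambda z_2^2 .$$
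Multiply them by $p_-/v_-$, $1$ and $1/\theta_-$, and linearize at $b_-=U_*$, $\Lambda=c_*$. The matrix multiplying $z'$ is that of $|\cdot|_*^2$. The matrix multiplying $z$ is the Hessian of (2.8). So there is one simple zero eigenvalue, and the others are negative. If $\tau\equiv0$, the same holds after the first equation is used to eliminate $z_1$.

Thus there is a $C^3$ centre manifold with parameters $(b_-,\Lambda)$. It is a curve, parametrized by $v$, with tangent $r+O(\rho)$, and it contains the equilibria $b_\pm$. On it the system reduces to $v'=\mathcal V(v)$.

For $b_-=U_*$ and $\Lambda=c_*$, take the scalar product of the multiplied equations with $r$. The linear terms vanish, and (2.9) gives $|r|_*^2\mathcal V=-Az_1^2+O(z_1^3)$. Hence $\mathcal V''=-2A/|r|_*^2+O(\rho)$ for all nearby parameters. Since $\mathcal V(v_\pm)=0$, the lemma follows with $y=(v-v_-)/\varepsilon$. ∎

### 2.3 A nonlinear Poincaré inequality

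Write $\langle\varphi\rangle=\int_0^1\varphi\,dy$ and $Q(\varphi)=\langle y(1-y)\varphi_y^2\rangle$. The norms $\|\cdot\|_2$ and $\|\cdot\|_4$ refer to $dy$.

The Legendre operator $-\partial_y\,y(1-y)\partial_y$ has eigenvalues $n(n+1)$, so $\|\varphi-\langle\varphi\rangle\|_2^2\le Q(\varphi)/2$. The function $\mathbf 1_{y>z}$ has variance $z(1-z)$, so Minkowski's inequality gives
$$\|\varphi-\langle\varphi\rangle\|_2\le\big\langle\sqrt{y(1-y)}\,|\varphi_y|\big\rangle .\tag{2.10}$$
Applying this to $\varphi^2$ yields
$$\|\varphi^2-\langle\varphi^2\rangle\|_2\le2\|\varphi\|_2\sqrt{Q(\varphi)}.\tag{2.11}$$

The next lemma is a coercive form of [12, Proposition 3.3].

**Lemma 5.** *If $\varphi\in H^1(0,1)$ and $\|\varphi\|_2\le M$, then*
$$\langle\varphi^2-\tfrac23\varphi^3\rangle\le0.97\,Q(\varphi)-\tfrac14\|\varphi\|_2^2+C_M\langle\varphi^2-2\varphi\rangle^2 .$$

*Proof.* Put $\chi=1-\varphi$ and $\alpha=\|\chi\|_2$. Then $\alpha^2-1=\langle\varphi^2-2\varphi\rangle$ and $2\langle\chi\rangle=\alpha^2+1-\|\varphi\|_2^2$. Therefore
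$$\langle\varphi^2-\tfrac23\varphi^3\rangle=\langle\tfrac13-\chi^2+\tfrac23\chi^3\rangle=\tfrac13(\alpha^2-1)^2-\tfrac{\alpha^2}3\|\varphi\|_2^2+\tfrac23\operatorname{Cov}(\chi,\chi^2).$$
By (2.11), the last term is at most $\frac43\alpha\|\chi-\langle\chi\rangle\|_2\sqrt Q$.

If $|\alpha^2-1|\le0.05$, this is at most $\frac{2\sqrt2}3\alpha Q\le0.97Q$, and $\alpha^2/3\ge1/4$. Otherwise it is at most $Q/2+\alpha^4$, and all bounded terms are absorbed by $C_M(\alpha^2-1)^2$. ∎

## 3. Shock layers

We choose a small number $\delta$, then a large number $K$, and then $\rho$. Until these are fixed, $C$ and $c$ are independent of all three, while $C_\delta$ may depend on $\delta$. All these constants are independent of $\varepsilon\le C\rho$ and of the parameters $\eta,m$ below. By scaling, we take $\nu=1$ until Proposition 8.

### 3.1 Layers and their optimization

Fix $\eta\in(0,\frac14]$. For $m\in[\eta,\frac14]$, put
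$$\omega(y)=\varepsilon k(y)\max(y,m)\max(1-y,\eta).$$
Let $y_m(\xi)$ solve $y'=\omega(y)$ with $y(0)=\frac12$. It passes from $0$ to $1$ on a bounded interval $I_m$, and we extend it by $0$ and $1$. Choose $\ell=\ell(\varepsilon,\eta)$ with $\ell\ge|I_m|+1/\varepsilon$ for all $m$.

The two end pieces, where $y<m$ or $1-y<\eta$, have length comparable to $1/\varepsilon$. On $I_m$,
$$\omega_0\le\omega\le C\varepsilon e^{-c\varepsilon|\xi|},\qquad \int_{I_m}(\omega-\omega_0)^2d\xi\le C\varepsilon m,\qquad -\partial_my_m\asymp(1-y_m/m)_+ .\tag{3.1}$$
The last relation follows by differentiating $\xi=\int_{1/2}^{y_m}dy/\omega$.

The *layer* with parameters $(X,m)$ is the pair
$$\psi=\tilde U(y),\qquad a=1+\lambda y,\qquad\text{where } y=y_m(x-X),\quad\lambda=K\varepsilon .$$
Let $H(U,y)=(1+\lambda y)E(U|\tilde U(y))$. By (2.2) and (2.3),
$$\partial_yH\ge\tfrac14\lambda E_*-C\varepsilon/K .\tag{3.2}$$
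So replacing any function $y(x)\in[0,1]$ by $y^\flat\le y$ changes $F$ by at most
$$\int(y-y^\flat)\big(C\varepsilon/K-\tfrac14\lambda E_*\big)\,dx.\tag{3.3}$$
This also applies to sharp shocks, for which $y$ is a step function.

At a fixed time, define
$$\Psi(X,m)=\int\big[H(U,y_m(x-X))-H(U,\mathbf 1_{x>0})\big]dx+\frac{\varepsilon X+m}K .$$
Call $(X,m)$ *optimal* if it minimizes $\Psi$ on $[X,X+\ell]\times[m,\frac14]$.

**Lemma 6.** *There is $C_1$, independent of $\delta$ and $K$, such that every optimal pair satisfies*
$$\Big|\int_X^{X+\xi}E_*\,dx\Big|\le C_1K^{-2}(\varepsilon^{-1}+|\xi|)\qquad(\xi\in I_m).\tag{3.4}$$

*Proof.* Each competitor $(X',m')$ has profile $y^\flat\le y$. By (3.3),
$$\int(y-y^\flat)E_*\,dx\le CK^{-2}\Big(\int(y-y^\flat)\,dx+X'-X+\frac{m'-m}\varepsilon\Big).$$
For $\xi>0$, take $X'=X+\xi+1/\varepsilon$ and $m'=m$. Then $y-y^\flat\ge c$ on $[X,X+\xi]$, and $\int(y-y^\flat)=X'-X$. This gives (3.4).

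For $\xi<0$, let $\Gamma$ be a large constant and put $y_0=1/(4\Gamma)$. We claim that $\int E_*\le C/(\varepsilon K^2)$ on each of the following sets.

1. The set $\{y_0\le y\le\frac12\}$, or the whole rear half of the layer if $m\ge y_0$. There $\omega\ge c\varepsilon$, and letting $X'\downarrow X$ gives $\int\omega E_*\le CK^{-2}$.

2. The set $\{\alpha/2\le y\le\alpha\}$, where $m\le\alpha\le y_0$. Take $X'=X$ and $m'=\Gamma\alpha$. Behind the point where $y=y^\flat=m'$, the function $y^\flat$ reaches $0$ within distance $C/\varepsilon$. The function $y$ needs distance at least $c\log\Gamma/\varepsilon$ to reach $\alpha$. Thus $y-y^\flat\ge\alpha/2$ on the set, while $\int(y-y^\flat)\le C\alpha/\varepsilon$.

3. The set $\{0<y\le m/2\}$, if $m<y_0$. Let $m'\downarrow m$ and use (3.1).

At most $C(1+\varepsilon|\xi|)$ such sets are needed to cover $[X+\xi,X]$. ∎

### 3.2 The estimate at a fixed time

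In the layer, $E,q,\zeta$ are taken relative to $b=\tilde U(y)$. The operator $\partial_y$ acts on them with $U$ fixed. A prime denotes the total derivative in $\xi=x-X$. Averages are $\langle\cdot\rangle=\int_{I_m}\cdot\ \omega\,d\xi$. Put
$$Z=\langle E\rangle,\qquad Y=\langle\partial_yH\rangle,\qquad \mathcal N=\int_{I_m}\mathcal L\,d\xi,$$
$$\mathcal L=\omega\,\partial_y\big[a(q-\Lambda E-\zeta\cdot J)\big]-a\tilde\theta\,\mathsf d .$$
By (2.1), a moving layer contributes to $\dot F$ the amount
$$\mathcal N-(\dot X-\Lambda)Y+\dot m\int_{I_m}\partial_my_m\,\partial_yH\,d\xi.\tag{3.5}$$

Let $W=U-\tilde U$. Split $I_m$ into $\mathcal G=\{|W|\le\delta\}$ and its complement $\mathcal B$, and set
$$D=\int_{\mathcal G}|W'|_*^2\,d\xi+\int_{\mathcal B}\mathsf d\,d\xi .$$

**Proposition 7.** *If (3.4) holds with $2C_1$ in place of $C_1$, then $|Y|\le C\varepsilon/K$ and*
$$\mathcal N\le-c(D+\varepsilon Z)+C_2Y^2/\varepsilon+C_\delta\varepsilon^3m,$$
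*where $C_2$ is independent of $K$.*

*Proof.* By (3.4), (3.1) and (2.3),
$$Z\le\langle(1+\varepsilon|\xi|)E\rangle\le CK^{-2}.\tag{3.6}$$
With (2.2), this gives the bound on $Y$. Put $\Delta=Z+D/\varepsilon$.

Let $W_d$ denote the components of $W$ on which dissipation acts: all three in case (B), and $(W_2,W_3)$ in case (N). Decompose $W=wr+W^\perp$ orthogonally for $|\cdot|_*$. Then $w$ is a linear function of $W_d$, and $|W'|_*^2\ge|r|_*^2\,w'^2$. Define
$$\bar w=\min(|W_d|,\delta),\qquad \phi=\min\big(1,(2-|W_d|/\delta)_+\big).$$
Where $|W_d|\le2\delta$, the state $U$ lies in a fixed compact set. There,
$$|W_d'|^2\le C(\mathsf d+\varepsilon^2\omega^2).\tag{3.7}$$

Let $\tilde J(y)=O(\varepsilon\omega_0)$ be the viscous flux of the exact travelling wave. It vanishes at $y=0$ and $y=1$. Hence $\mathcal N$ is also the integral of
$$\mathcal L^\sharp=\mathcal L+(a\phi\,\tilde J\cdot\zeta)' .$$

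**Step 1: the set $\mathcal G$.** We have $\tilde\theta\mathsf d+\omega\,\partial_y\zeta\cdot J=J\cdot\zeta'-J_2u'\zeta_3$. Thus, almost everywhere on $\mathcal G$,
$$\mathcal L^\sharp=\lambda\omega(q-\Lambda E)+a\omega\mathcal R-(J-\tilde J)\cdot(a\zeta)'+a(J_2u'-\tilde J_2\tilde u')\zeta_3,\tag{3.8}$$
where $\mathcal R=\partial_y(q-\Lambda E)+\tilde J_y\cdot\zeta+\tilde J_2\tilde u_y\zeta_3$. By (2.2),
$$\partial_y(q-\Lambda E)=-\tilde u_y(p-\tilde p)+(\Lambda\tilde u_y-\tilde p_y)W_2-\Lambda\tilde p_yW_1+\Lambda\tilde\theta_y(s-\tilde s).$$
The profile equations are
$$\tilde J_{1,y}=-\Lambda\tilde v_y-\tilde u_y,\qquad \tilde J_{2,y}=-\Lambda\tilde u_y+\tilde p_y,\qquad \tilde J_{3,y}+\tilde J_2\tilde u_y=-\Lambda c_v\tilde\theta_y+\tilde p\,\tilde u_y .$$
The linear part of $\zeta$ is $(\tilde pW_1/\tilde v,\,W_2,\,W_3/\tilde\theta)$. Substitution shows that $\mathcal R$ has no linear part. Also $\tilde J_y=O(\varepsilon\rho)$. So (2.8) and (2.9) give
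$$\mathcal R\le\varepsilon\big(Aw^2+C|W||W^\perp|+C\delta|W|^2\big),$$
$$q-\Lambda E\le-c|W^\perp|^2-\tfrac23Aw^3+C\bar w^4+C\rho|W|^2 .$$

For the dissipative components, write $(\mu_1,\mu_2,\mu_3)=(\tau,\mu,\kappa)$. Then
$$J_i-\tilde J_i=\frac{\mu_i(\theta)}vW_i'+O\big(\varepsilon\omega|W|+\varepsilon(\omega-\omega_0)\big),\qquad \zeta_i'=\frac{\partial\zeta_i}{\partial U_i}W_i'+O(\varepsilon\omega|W|).$$
By Young's inequality, the last two terms of (3.8) sum to at most
$$-(1-C\delta)|W'|_*^2+C_\delta\big(\lambda^2\omega^2|W|^2+\varepsilon^2(\omega-\omega_0)^2\big).$$
Altogether, on $\mathcal G$,
$$\begin{aligned}\mathcal L^\sharp\le{}&-(1-C\delta)|W'|_*^2-c\lambda\omega|W^\perp|^2+\varepsilon A\omega\big(w^2-\tfrac23Kw^3\big)\\&+C\lambda\omega\bar w^4+C\delta\varepsilon\omega E+C_\delta\varepsilon^2(\omega-\omega_0)^2 .\end{aligned}\tag{3.9}$$

**Step 2: the set $\mathcal B$.** Here $E\ge c\delta^2$, so $1+E_*\le C_\delta E$. Let $g=(f-2f(U_*))_+$, which vanishes on $\mathcal G$. From (2.2), (2.7) and (3.7),
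$$|q|\le C|W_2|+C_\delta g^2E,\qquad |\partial_y(q-\Lambda E)|\le C_\delta\varepsilon(1+g^2)E,$$
$$|\partial_y(a\zeta)\cdot J|\le C_\delta\lambda(1+g)\sqrt{\mathsf dE},\qquad |(a\phi\,\tilde J\cdot\zeta)'|\le C\varepsilon\omega(1+\sqrt{\mathsf d}).$$

We also have $C|W_2|\le\frac14\Lambda E+C_\delta\bar w^4$. This is immediate if $|W_2|$ is below a small multiple of $\delta^2$. Otherwise $\bar w$ is bounded below in terms of $\delta$, and we use Young's inequality. Therefore, on $\mathcal B$,
$$\mathcal L^\sharp\le-c\,\mathsf d-c\lambda\omega E+C_\delta\lambda\omega(\bar w^4+g^2E).\tag{3.10}$$

**Step 3: the terms $\bar w^4$ and $g^2E$.** Since $\omega\ge\omega_0$, any function $\varphi$ on the layer satisfies
$$\varepsilon A\,Q(\varphi)\le(1+C\rho)\,|r|_*^2\int_{I_m}\varphi'^2\,d\xi .\tag{3.11}$$
With (3.7), this gives $Q(\bar w)\le C\Delta$. By (2.11),
$$\langle\bar w^4\rangle\le CZ\Delta .\tag{3.12}$$

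By (3.6), $\mathcal G$ contains a point with $|\xi|\le1/\varepsilon$. Integrate $g'$ from that point, using (2.7) and (3.4). This gives $g(\xi)^2\le CD(\varepsilon^{-1}+|\xi|)$. So (3.6) implies
$$\lambda\langle\bar w^4+g^2E\rangle\le C\varepsilon\Delta/K .$$

Put $P^2=\langle|W^\perp|^2\mathbf 1_{\mathcal G}+E\mathbf 1_{\mathcal B}\rangle$, so that $P^2\le CZ$. Integrating (3.9) and (3.10),
$$\begin{aligned}\mathcal N\le{}&-\int_{\mathcal G}|W'|_*^2-c\int_{\mathcal B}\mathsf d-c\lambda P^2+\varepsilon A\big\langle(w^2-\tfrac23Kw^3)\mathbf 1_{\mathcal G}\big\rangle\\&+C\delta\varepsilon\Delta+C_\delta\varepsilon^3m .\end{aligned}\tag{3.13}$$

**Step 4: the main term.** Suppose first that $\Delta\ge1/K$. Then $Z\le C\Delta/K$. By (3.12), the average in (3.13) is at most $CZ+CKZ\sqrt\Delta\le C\Delta/\sqrt K$. The proposition follows.

Now suppose $\Delta<1/K$. Write $\phi w=w_0+w_1$, where $w_0'=w'\mathbf 1_{\mathcal G}$ and $\langle w_1\rangle=0$. The derivative of $w_1$ vanishes almost everywhere on $\mathcal G$. By (2.10), (3.7) and (3.11),
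$$\|w_1\|_2^2\le\langle\mathbf 1_{\mathcal B}\rangle Q(w_1)\le C_\delta P^2\Delta\le P^2 .$$
Also $|\phi w|^2\le C\delta^2\le CE$ on $\mathcal B$. It follows that
$$\|W\mathbf 1_{\mathcal G}-w_0r\|_2\le CP,\qquad \|w_0\|_2^2\le CZ,\qquad Z\le C(\|w_0\|_2^2+P^2).\tag{3.14}$$
By (2.11), $\|w_0\|_4^4\le CZ\Delta$. So replacing $w\mathbf 1_{\mathcal G}$ by $w_0$ changes the average in (3.13) by at most
$$CP\big(\sqrt Z+K\sqrt{Z\Delta}\big)\le CP\sqrt\Delta .$$

On the line $W=wr$, the leading parts of $E$ and $\partial_yE$ are $c_*^2w^2$ and $-2\varepsilon c_*^2w$. Thus (2.2), (3.6) and (3.14) give
$$\big|Y/(\varepsilon c_*^2)-\langle Kw_0^2-2w_0\rangle\big|\le C(P+\delta\sqrt Z).$$
Apply Lemma 5 to $Kw_0$, whose norm is bounded independently of $\delta$ and $K$. With (3.11), we obtain
$$\varepsilon A\big\langle w_0^2-\tfrac23Kw_0^3\big\rangle\le0.98\int_{\mathcal G}|W'|_*^2-\frac{\varepsilon A}4\|w_0\|_2^2+\frac{CY^2}\varepsilon+C\varepsilon(P^2+\delta^2Z).$$

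Insert this in (3.13). By (3.14), the negative terms dominate $c\varepsilon\Delta+c\lambda P^2$, with $c$ independent of $\delta$ and $K$. They absorb the remaining errors $C\varepsilon(\delta\Delta+P\sqrt\Delta+P^2)$. ∎

### 3.3 Moving a layer

We return to general $\nu$, so that $y=y_m((x-X)/\nu)$.

**Proposition 8.** *For suitable fixed $\delta,K,\rho$, the following holds. Let $U$ be a strong solution with end states within $\rho$ of $U_*$. From any initial time and parameters, there is a motion of $(X,m)$ consisting of Lipschitz arcs and finitely many jumps. The position $X$ is nondecreasing, and each of its jumps has length at most $2\nu\ell$.*

*Stop the motion at any moment, possibly between simultaneous jumps, after an elapsed time $t$. The total contribution of the layer to the change of $F$ is at most*
$$-cG-c\int\Big(\int_{\rm layer}\mathsf d\,dx-1\Big)_+dt+\varepsilon\eta t+\nu,\tag{3.15}$$
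*where $G=\varepsilon\big(\int|\dot X-\Lambda|^2dt+\sum\text{jumps of }X\big)$.*

*Proof.* Rescale to $\nu=1$. We alternate two operations.

*Optimization.* Jump to a minimizer of $\Psi$ on $[X,X+2\ell]\times[m,\frac14]$. If $X$ increases by at most $\ell$, the new pair is optimal. Otherwise, repeat.

Near the end state, $|\partial_yH|\le C\varepsilon\rho<\varepsilon/(2K)$. So $\Psi\to\infty$ as $X\to\infty$, and the repetition terminates. Each jump decreases $F+m/K$ by at least $\varepsilon/K$ times its length.

*Evolution.* From an optimal pair, solve
$$\dot X=\Lambda+2C_2Y/\varepsilon,\qquad \dot m=-\varepsilon^2(m-\eta).$$
The right side is continuous, so a solution exists. While (3.4) holds with $2C_1$, we have $|\dot X-\Lambda|\le C/K\le\Lambda/2$. Since $E_*$ is bounded and uniformly continuous, this condition persists for a positive time independent of the starting point. That time may depend on $U$, $\varepsilon$ and $\eta$. At its end we optimize again.

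By (3.1) and (2.2), the last term of (3.5) is at most $C\varepsilon(\lambda Z+\varepsilon\sqrt{mZ})$. By Proposition 7, the whole of (3.5) is therefore at most
$$-cD-C_2Y^2/\varepsilon+C_\delta\varepsilon^3m .$$
For small $\rho$ we have $C_\delta\varepsilon^3m+\dot m/K\le\varepsilon\eta$. Also $\int_{I_m}\mathsf d\le CD+1$. Sum the changes of $F+m/K$ and scale back. ∎

From now on $\delta,K,\rho$ are fixed, and $\delta_0\ll\rho$.

By (3.3), a sharp shock can be replaced by a layer just ahead of it, increasing $F$ by at most $C\nu\ell$. A layer can be replaced by a sharp shock at $X+\nu\ell$ with the same bound.

## 4. Uniform bounds

Let $\mathcal H(t)=\int(E_*-1)_+\,dx$. By (2.3), $\mathcal H\le2F$ for every comparison pair $(a,\psi)$.

**Lemma 9.** *Suppose $t_\nu\le T$ and $\sup_{t\le t_\nu}\mathcal H+\int_0^{t_\nu}\!\int\mathsf d\le M$. Then*
$$\sup_z\int_0^{t_\nu}\!\!\int_z^{z+1}\Pi\,dx\,dt\to0\qquad(\nu\to0).$$

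*Proof.* In case (N), (2.6) gives $\Pi^2\le C\nu\mathsf d(1+E_*)$, and Cauchy–Schwarz concludes. In case (B), it gives
$$\Pi^2\le C\nu(\tau/v+\tau)\,\mathsf d\,(1+E_*).$$
So it suffices to show that $\nu\|\tau/v\|_\infty$ and $\nu\|\tau\|_\infty$ tend to zero in $L^1(0,t_\nu)$.

By (B), $\nu|\partial_x\sqrt{\tau/v}|^2\le C\mathsf d$. Hence, for large $L$,
$$\nu\|\tau/v\|_\infty\le2\nu L+C\,|\{\tau/v>L\}|\int\mathsf d\,dx .$$
Since $\mathcal H\le M$, the measure on the right tends to zero uniformly as $L\to\infty$. This proves the first assertion.

The second is trivial if $\beta=0$, so let $\beta>0$. Fix $\alpha>0$ and $n\ge1$, and define $\Theta$ by $\nu\Theta^\beta=\alpha e^{-\beta n}$. Then $\Theta\to\infty$ as $\nu\to0$. Put
$$\chi(\theta)=\min\big(1,n^{-1}\log_+(\theta/\Theta)\big),\qquad \mathsf d_3=\frac{\nu\kappa\theta_x^2}{v\theta^2}.$$
Multiply the temperature equation by $\chi/\theta$ and integrate. We use $\theta\chi'\le1/n$ and
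$$\int_0^\theta\frac{\chi(z)}z\,dz\le\frac\theta\Theta\mathbf 1_{\theta>\Theta},\qquad \frac{J_2u_x}\theta-\frac{Ru_x}v\ge-\frac{R^2\theta}{4\nu\mu v}.$$
The result is
$$\iint\chi\,\mathsf d_3\le\frac{CM}\Theta+\frac Mn+C\iint_{\theta>\Theta}\frac\theta{\nu\mu v}.$$
On $\{\theta>\Theta\}$ we have $1/(\nu\mu v)\le C_{\alpha,n}\,\nu\tau/v$. Also $\int_{\theta>\Theta}(\theta+v)\,dx\le CM$. So the last term tends to zero by the first assertion.

Finally, $\chi=1$ where $\nu\theta^\beta\ge\alpha$. Integrating $\partial_x\sqrt{\nu\theta^\beta}$ over that set gives
$$\nu\|\theta^\beta\|_\infty\le2\alpha+CM\int\chi\,\mathsf d_3\,dx .$$
Integrate in time. Let $\nu\to0$, then $n\to\infty$, then $\alpha\to0$. ∎

**Lemma 10.** *Under the hypotheses of Theorem 1, there is $M=M(T,U_0,e_0)$ such that, for small $\nu$,*
$$\sup_{t\le T}\mathcal H+\int_0^T\!\!\int\mathsf d+\sup_z\int_0^T\!\!\int_z^{z+1}p\le M .$$
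*Moreover, $\pi_\nu:=\sup_z\int_0^T\!\int_z^{z+1}\Pi\to0$.*

*Proof.* Let $(b,U_r)$ be a 3-shock whose strength is a small fixed multiple of $\rho$. Since $\delta_0\ll\rho$, both $u_b-u_l$ and $u_b-u_r$ are at least a fixed $c>0$.

Take $\psi$ with a stationary jump from $U_l$ to $b$ at $z\in[0,1]$, followed by a layer from $b$ to $U_r$. The layer starts just to the right of $1$ and moves by Proposition 8, with $\eta=\frac14$. Its motion does not depend on $z$.

Average $F$ over $z$. In (2.5) the pressure has the favourable sign, and $\int_0^1|u|\le C(1+F)$. So (2.4) and (3.15) give
$$F(t)+c\int_0^t\!\!\int\mathsf d+c\int_0^t\!\!\int_0^1p\le F(0)+1+C\int_0^t\Big(1+F+\int_0^1\Pi\Big).$$
By (2.3), $F(0)$ is bounded.

Let $t_\nu\le T$ be the largest time with $\int_0^{t_\nu}\!\int_0^1\Pi\le1$. Gronwall's inequality verifies the hypothesis of Lemma 9. That lemma forces $t_\nu=T$ for small $\nu$. This proves everything except the pressure bound on other unit intervals.

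For $[z_0,z_0+1]$ with $z_0\ge1$, use the successive states $U_l,U_r,b,U_r$. Average the first jump over $[0,1]$ and the second over $[z_0,z_0+1]$. The third is a layer starting just to the right of $z_0+1$. Now $F(0)$ is bounded uniformly in $z_0$, and the contribution of the first jump is already controlled. The second jump again gives $-c\iint p$, and $F\ge0$ yields the bound. The case $z_0\le-1$ is symmetric. ∎

## 5. Front tracking and proof of Theorem 1

We use the following standard facts [1, 2].

**Wave curves.** Near $U_*$ there are three $C^2$ wave curves, which we parametrize by $\sigma$ with $|\sigma|=|[v]|$. Family 2 consists of contacts. In families 1 and 3, $\sigma>0$ gives a rarefaction and $\sigma<0$ a shock. Every small jump resolves into three waves, with strengths bounded by a multiple of the jump. When waves $\sigma,\sigma'$ interact, the outgoing strength in each family equals the sum of the incoming strengths in that family, up to $O(|\sigma\sigma'|)$.

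**The semigroup.** On data near $U_*$ with small variation, $S_t$ is uniformly Lipschitz in $L^1$ and increases total variation by at most a constant factor. For step data and short times, it patches together the Riemann solutions. For a Lipschitz curve $\psi$ in its domain, [2, Theorem 2.9] gives
$$\|\psi(t_2)-S_{t_2-t_1}\psi(t_1)\|_{L^1}\le C\int_{t_1}^{t_2}\liminf_{h\downarrow0}\frac{\|\psi(t+h)-S_h\psi(t)\|_{L^1}}h\,dt.\tag{5.1}$$

Fix a small $\eta>0$ and an integer $N$ with $2^{-N}\le\eta$. Choose a step function $\psi_0$ with end states $U_l,U_r$, variation at most $V$, and $\|\psi_0-U_0\|_{L^1}\le\eta$. If $U_0$ is a step function, take $\psi_0=U_0$.

### 5.1 Interaction rules

A *configuration* is an ordered list of fronts. Its states are computed from $U_l$, from left to right. Each front is one of the following:

- a *wave*, with a family, a strength $\sigma$, and a generation $n\le N$;
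- a *defect*, meaning a jump $b\mapsto b+\sigma$ with $\sigma\in\mathbb R^3$, counted as family 2 and generation $N$.

Initially, resolve the jumps of $\psi_0$ and split rarefactions into pieces of size at most $\eta$. These fronts have generation 1. Fronts of zero strength are always deleted.

Two adjacent fronts may interact if the family of the left one is at least that of the right one. We exclude two fronts of family 2, and two rarefactions of the same family. Let the strengths be $\sigma,\sigma'$ and the generations $n,n'$.

**(a) If $n+n'\le N$,** solve the Riemann problem. Outgoing waves in the incoming families continue the incoming fronts. In a merger, a front of lowest generation survives. The other outgoing waves are new and have generation $n+n'$. New rarefactions are split into pieces of size at most $\eta$.

**(b) If $n+n'>N$,** let the fronts cross with unchanged strengths, or merge with strength $\sigma+\sigma'$. This changes the state on their right by $O(|\sigma||\sigma'|)$.

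- If one front is a defect, adjust it to restore that state.
- Otherwise, insert a new defect to the right, at distance between 1 and 2, which restores the states beyond it. Fronts in between keep their strengths.

Each front acts on states with Lipschitz constant $1+C|\sigma|$. So in (b), all changes of states and defects are $O(|\sigma||\sigma'|)$.

**Lemma 11.** *For any sequence of such interactions:*

1. *The total strength is at most $CV$, and $\sum2^{n+n'}|\sigma||\sigma'|\le CV^2$, summed over interactions.*
2. *Every rarefaction has size at most $2\eta$.*
3. *The numbers of fronts and interactions are at most some $\bar n=\bar n(\psi_0,\eta,N)$. Only finitely many lists can occur.*

*Proof.* (1) Give each front the weighted strength $\hat\sigma=2^n|\sigma|$. Let $\hat V$ be their sum. Let $\hat Q$ be the sum of their products over all pairs whose left family is at least their right family. At each interaction, $\hat V$ increases by at most $C\hat\sigma\hat\sigma'$, and $\hat Q$ decreases by at least $(1-C\hat V)\hat\sigma\hat\sigma'$. For defects this uses $2^N\le2^{n+n'}$. As in Glimm's argument, $\hat V+C\hat Q$ is nonincreasing for small $V$, and the claims follow.

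(2) Crossings preserve the sign of a strength, and two shocks merge into a shock. Merging with a shock does not enlarge a rarefaction. Crossing a front $\sigma'$ multiplies its size by at most $1+C|\sigma'|$.

Follow a 3-rarefaction from its creation, and consider the total strength of families 1 and 2 on its right. Each crossing removes $|\sigma'|$ from this total. All interactions together add at most $CV^2$. So the rarefaction crosses total strength at most $CV$, and its size stays below $e^{CV}\eta$.

(3) Two given fronts interact at most once. Each new wave comes from two waves of lower generation, and an interaction creates at most $C/\eta$ waves. Induction on the generation bounds the number of waves. Each defect is created by a pair of waves, so the number of defects is bounded too. Finally, each step is determined by the interacting pair and the place of the new defect in the list. ∎

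In particular,
$$\sum_{\text{type (b)}}|\sigma||\sigma'|\le C\eta.\tag{5.2}$$
By (3), the shock strengths that can occur are bounded below. So for fixed $\eta$, all layers have width $O(\nu)$.

Define the weight by
$$a(x)=\prod(1+K|\sigma|),$$
where the product runs over the shocks such that $x$ lies ahead of them. Then $1\le a\le2$. In each family, an interaction increases the total shock strength by at most $C|\sigma||\sigma'|$. Thus, at an interaction of two fronts located at the same point,
$$a_{\rm new}\le(1+C|\sigma||\sigma'|)\,a_{\rm old}.\tag{5.3}$$

### 5.2 Motion of the fronts

Call a line $x=x(t)$ *good* if $\int\Pi(t,x(t))\,dt\le\sqrt{\pi_\nu}$, integrating from its starting time to $T$. Fix a starting time and a bounded speed. By Lemma 10 and Chebyshev's inequality, the starting points in any unit interval that do not give good lines have measure at most $C_T\sqrt{\pi_\nu}$. So for small $\nu$, every interval of a fixed length contains a good starting point.

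Choose $h>0$ small in terms of $\eta,\bar n,M$ and the spacing of the jumps of $\psi_0$. Put $h_j=h^{j+1}$. Move the initial jumps by at most $h$ onto good vertical lines.

The construction proceeds in stages. At the start of stage $j\ge1$, all fronts are sharp. They form clusters located at points at least $h_{j-1}/4$ apart. Each cluster is ordered by family and contains at most one front of family 2. Fronts of family 2 never move.

*Separation.* In each cluster, move the acoustic fronts forward by at most $5\bar nh_j$, so that all gaps are at least $3h_j$. There is room to select each position from an interval of length $h_j$. Place each rarefaction on a good line with the speed of Lemma 3. Replace each shock by a layer just ahead of it. Its weight is the weight of Section 3, multiplied by the constant value of $a$ behind the shock.

*Motion.* Rarefactions follow their lines, and layers move by Proposition 8. Simultaneous jumps are performed one at a time. Stop at time $T$, or as soon as some gap is at most $h_j$. All gaps are then at least $h_j-O(\nu)$, so no layer has met another front. Make the shocks sharp again.

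Every acoustic front moves forward. Adjacent rarefactions of the same family separate, because their speeds are means of an increasing characteristic speed. Hence the pair that stopped the stage is allowed to interact.

*Interaction.* Bring this pair to a common point by forward moves.

- If one front has family 2, use its position.
- If the families are 3 and 1, use a good vertical line between them.
- If the families agree, use a good vertical line at most $h_j/2$ ahead of the leading front.

Apply rule (a) or (b). Every contact then lies on a good line.

Place a new defect at a point $z$, at distance at least $h_j$ from all fronts, such that
$$\int_0^T(1+|u|+p+\Pi)(t,z)\,dt\le M'.\tag{5.4}$$
By Lemma 10 and Chebyshev's inequality, the permitted unit interval contains such a point. Here and below, $M'$ may depend on $T,U_0,e_0$, but not on $\eta$ or $\nu$.

This completes the stage. By Lemma 11, time $T$ is reached after at most $\bar n+1$ stages.

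### 5.3 The energy estimate

Let $G$ now be the sum of the quantities in Proposition 8, over all shocks and stages up to the current time. Below, $o(1)$ refers to $\nu\to0$ with $\eta$ and $h$ fixed.

By (2.3), $F(0)\le Ce_0+C\eta+o(1)$. The increases of $F+cG$ are bounded as follows.

- **Layers** contribute at most $C\eta T+o(1)$, by (3.15). This includes the conversions to and from sharp shocks.
- **Contacts** contribute $o(1)$, by (2.4) and (2.5), since they lie on good lines.
- **Rarefactions** contribute at most $C\int\sum\sigma^2\,dt+o(1)\le C\eta T+o(1)$, by Lemmas 3 and 11.
- **Defects** contribute at most $M'\eta$, by (2.4), (2.5) and (5.4). Their maximal sizes sum to at most $C\eta$, by (5.2).
- **Changes of state in rule (b)** occur on intervals of length at most 2. By (2.2), Lemma 10 and (5.2), they cost at most $M'\eta$.
- **Forward moves** in the separation and interaction steps cost at most $M'\sqrt{\bar nh}$ each, by Lemma 3 and (3.3). There are $O(\bar n^2)$ of them, so their total is at most $\eta$ for small $h$.
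- **Changes of weight** multiply $F$ by factors whose product is at most $e^{CV^2}$, by (5.3).

Therefore
$$\sup_{t\le T}F(t)+cG(T)\le Ce_0+M'\eta+o(1).\tag{5.5}$$

Let $\psi^{\nu,\eta}$ be the step function obtained by replacing each layer by a sharp shock at distance $\nu\ell$ ahead of its centre. Its variation is at most $CV$. By (3.3),
$$\int E(U^\nu|\psi^{\nu,\eta})\,dx\le F+o(1).\tag{5.6}$$

### 5.4 Identification of the limit

Apply (5.1) between the jumps of $t\mapsto\psi^{\nu,\eta}(t)$. Contacts are exact solutions, so the integrand is at most
$$C\Big(\sum_{\rm shocks}|\sigma||\dot X-\Lambda|+\sum_{\rm rarefactions}\sigma^2+\sum_{\rm defects}|\sigma|\Big).$$
By Cauchy–Schwarz, its time integral is at most $C\sqrt{VTG}+C\eta T$.

The jumps in time have total $L^1$ size at most $CG+C\eta+o(1)$. They come from the jumps of layers, the forward moves, the conversions, and rule (b). The Lipschitz property of $S_t$ now gives
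$$\sup_{t\le T}\|\psi^{\nu,\eta}(t)-S_tU_0\|_{L^1}\le C\big(\sqrt{VTG}+G\big)+M'\eta+o(1).$$

Combine this with (5.5) and (5.6), and let $\eta=\eta(\nu)$ tend to zero sufficiently slowly. This proves (1.3) and (1.4).

Both $\psi^\nu(t)$ and $S_tU_0$ lie within $CV$ of $U_l$. Hence
$$\|\psi^\nu(t)-S_tU_0\|_{L^2}^2\le CV\|\psi^\nu(t)-S_tU_0\|_{L^1},$$
and (2.3) gives (1.5). If $U_0$ is a single shock, there is one front and no interaction, so $\psi^\nu(t)$ is a translate of $U_0$. This completes the proof of Theorem 1. ∎
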